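\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[a4paper,left=3cm,right=3cm,top=3cm,bottom=2.6cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newcounter{theor}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{teor}[theor]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PV}{\mathcal{P}}
\newcommand{\sfe}{\mathbb{S}^{n-1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\GL}{GL}
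\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Polar volume constraints]{Sharp polar volume constraints\\ for Minkowski additive operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp affine inequality for the polars of the bodies $aK+b(-K)$, averaged over the centre of polarity and over the ratio $a/b$, with equality only for simplices. It comes from a comparison theorem for convex cones: the canonical volume of an order interval $[c,Rc]$ is smallest for the orthant. The limiting case $a=b$ is Makai's conjectured inequality for the polar of the difference body. It yields, in every dimension and with the equality cases, the least volume of a convex body of given lattice width and the dual Minkowski theorem conjectured by \'Alvarez Paiva, Balacheff and Tzanev.
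\end{abstract}

\maketitle

\section{Introduction}

Write $\K^n$ for the family of non-empty compact convex subsets of $\R^n$, $\K^n_n$ for those with interior points, and $V_n$ for volume. A map $\Phi:\K^n\longrightarrow\K^n$ is \emph{Minkowski additive} if $\Phi(K+M)=\Phi K+\Phi M$ for all $K,M\in\K^n$. The basic example is the difference body $DK=K+(-K)$. By the inequalities of Brunn--Minkowski and Rogers--Shephard \cite{RS57},
\begin{equation}\label{RS}
2^nV_n(K)\le V_n(DK)\le\binom{2n}{n}V_n(K),\qquad K\in\K^n.
\end{equation}
Abardia-Ev\'equoz, Colesanti and Saor\'in G\'omez \cite{ACS1,ACS2} say that $\Phi$ satisfies a \emph{volume constraint} (VC) if $V_n(\Phi K)/V_n(K)$ lies between two positive constants. They found that few operators do so. Below, $\st(K)$ is the Steiner point.

\begin{teor}[\cite{ACS1}]\label{ACS}
Let $\Phi$ be Minkowski additive, continuous and translation invariant, and let it satisfy (VC).
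\begin{enumerate}
\item[\emph{(i)}] If $n\ge2$ and $\Phi$ is monotonic, then $\Phi K=g(DK)$ for some $g\in\GL(n)$.
\item[\emph{(ii)}] If $n\ge3$ and $\Phi$ commutes with rotations, then $\Phi K=a(K-\st(K))+b(\st(K)-K)$ for some $a,b\ge0$ with $a+b>0$.
\end{enumerate}
\end{teor}

This paper concerns the sharp constraints on the volume of the \emph{polars} of these bodies. For the difference body, the upper bound $V_n(K)V_n((DK)^\circ)\le2^{-n}V_n(B^n)^2$ follows from \eqref{RS} and the Blaschke--Santal\'o inequality. The lower bound is the subject of a conjecture made by Makai \cite{Makai} in 1978, which says that simplices are extremal.

Up to scaling, translation and reflection, the operators in Theorem~\ref{ACS}(ii) with $ab>0$ and $a\ne b$ form the family in the next definition. The difference body is its rescaled limit as $s\to0$.

\begin{definition}\label{def P}
For $s>0$ and $K\in\K^n_n$ let
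$$
\Phi_sK=K+\frac{1}{e^s-1}\,DK=\frac{e^sK+(-K)}{e^s-1},\qquad
\PV_s(K)=\int_KV_n\big((\Phi_sK-z)^\circ\big)\,dz.
$$
\end{definition}

The operator $\Phi_s$ commutes with affine maps, so $\PV_s$ is an affine invariant. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge1$, $K\in\K^n_n$ and $L>0$. Then
$$
\int_0^L\PV_s(K)\,ds\ \ge\ \frac{L^{n+1}}{n!},
$$
with equality if and only if $K$ is a simplex.
\end{theorem}

The limit $L\to0$ is Makai's conjecture.

\begin{theorem}\label{makai}
Let $n\ge1$ and $K\in\K^n_n$. Then
$$
V_n(K)\,V_n\big((DK)^\circ\big)\ \ge\ \frac{n+1}{n!},
$$
with equality if and only if $K$ is a simplex.
\end{theorem}

Among the normalized operators of Theorem~\ref{ACS}, this bound is attained only by linear images of $D$; see Corollary~\ref{operators}.

\medskip

Makai's motivation came from the geometry of numbers. The \emph{lattice width} of $K$ is $\omega(K)=\min\{h(DK,u):u\in\Z^n\setminus\{0\}\}$. It is the first of the successive minima $\omega_1\le\dots\le\omega_n$ of $(DK)^\circ$ with respect to $\Z^n$. Put $T_n=\conv\{e_1,\dots,e_n,-e_1-\dots-e_n\}$.

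\begin{theorem}\label{lattice}
Let $n\ge2$ and $K\in\K^n_n$.
\begin{enumerate}
\item[\emph{(i)}] We have
$$
V_n(K)\ \ge\ \frac{n+1}{n!}\prod_{j=1}^n\frac{\omega_j}{2}\ \ge\ \frac{n+1}{n!}\Big(\frac{\omega(K)}{2}\Big)^n.
$$
The two outer terms are equal if and only if $K$ is a positive homothet of $AT_n$ for some $A\in\GL(n,\Z)$.
\item[\emph{(ii)}] If the origin is the only point of $\Z^n$ in $\inte K$, then $V_n(K^\circ)\ge(n+1)/n!$. Equality holds if and only if $K^\circ=AT_n$ for some $A\in\GL(n,\Z)$.
\end{enumerate}
\end{theorem}

Part (i) determines the thinnest lattice arrangements of convex bodies that meet every hyperplane; their density is $(n+1)/(2^nn!)$. Part (ii) was conjectured in \cite{ABT}.

\medskip

We now describe earlier work. In the plane, Theorem~\ref{makai} is due to Eggleston \cite{Eggleston}, the lattice width bound to Fejes T\'oth and Makai \cite{FM}, and the version with successive minima to Henk and Xue \cite{HX}. See also \cite{GS}. In higher dimensions, \eqref{RS} and Kuperberg's reverse Santal\'o inequality \cite{Kuperberg} give the following.

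\begin{teor}[\cite{ABT}]
If the origin is the only lattice point in the interior of $K\in\K^n_n$, then $V_n(K^\circ)\ge(\pi/4)^n/n!$.
\end{teor}

Proofs of Mahler's conjecture, for symmetric and for general bodies, appeared in 2026 \cite{OA1,OA2}. The symmetric case and \eqref{RS} give Theorem~\ref{makai} with a constant that is too small by a factor of order $\sqrt n$. For symmetric $K$, the number $\PV_s(K)$ is a multiple of the volume of a ball in a Funk geometry. Such volumes were studied by Faifman \cite{Faifman} and by Faifman, Vernicos and Walsh \cite{FVW}. Lower bounds with non-sharp constants for the volume of balls in Hilbert geometries are due to Vernicos \cite{Vernicos}.

All our results come from a theorem on cones. Here $C^*$ is the dual cone, $\varphi_C(x)=\int_{C^*}e^{-\langle x,u\rangle}du$ is the characteristic function of $C$, and $[x,y]=(x+C)\cap(y-C)$.

\begin{theorem}\label{cones}
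Let $C\subset\R^N$ be a proper cone, $c\in\inte C$ and $L>0$. Then
$$
\int_{[c,\,e^Lc]}\varphi_C(x)\,dx\ \ge\ L^N,
$$
with equality if and only if $C$ is simplicial.
\end{theorem}

The sets $[c,e^Lc]$ are the balls of the Thompson metric. So Theorem~\ref{cones} is a sharp volume comparison with the flat model, valid for every centre and every radius.

The analytic method is not ours. It comes from the proof of the symmetric Mahler inequality \cite{OA1}: one pulls back a Monge--Amp\`ere mass estimate through a planar domain whose harmonic measure has a prescribed real part. Such domains were constructed by Gross \cite{Gross}, and complex analysis on tube domains entered the subject with Nazarov \cite{Nazarov}. We replace the uniform law by the law $dt/(Lt)$. This law is adapted to the projective geometry of the cone, and it lets us apply an inequality of Rogers and Shephard \cite{RS58} at each point of the order interval. We prove everything that is needed and use no result of \cite{OA1,OA2}.

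Two limitations should be stated. First, Theorem~\ref{makai}, and hence Theorem~\ref{lattice}, can also be deduced quickly from \cite{RS58} and the symmetric Mahler inequality in dimension $n+1$ (Remark~\ref{rem mahler}). We do not know a reference for this deduction, but it may be known. The new inequalities are Theorems~\ref{main} and~\ref{cones}, for which that argument gives only a weaker bound. Second, we prove the inequality for $\PV_s$ only after integration in $s$. We do not know whether $\PV_s(K)\ge(n+1)s^n/n!$ for each $s$.

\medskip

Section~\ref{prelim} fixes notation. Section~\ref{domain} constructs the planar domain, and Section~\ref{intervals} proves Theorem~\ref{cones}. Theorems~\ref{main} and~\ref{makai} are derived in Section~\ref{additive}, and Theorem~\ref{lattice} in Section~\ref{sec lattice}. The appendix contains proofs of two standard facts.

\section{Preliminaries}\label{prelim}

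\subsection{Notation}
The scalar product $\langle\cdot,\cdot\rangle$ of $\R^N$ is extended to $\C^N$ as a complex bilinear form. We write $B^n$ for the Euclidean unit ball, $\sfe$ for its boundary and $\D$ for the open unit disc in $\C$. Integrals over subsets of $\C$ or $\C^N$ refer to Lebesgue measure.

\subsection{Convex bodies}
Our general references are \cite{Gruber,Schneider}. The support function of $K$ is $h(K,u)=\max_{x\in K}\langle x,u\rangle$. If $0\in\inte K$, the polar body is $K^\circ=\{u:h(K,u)\le1\}$, and
\begin{equation}\label{polar volume}
V_n(K^\circ)=\frac1n\int_{\sfe}h(K,u)^{-n}du=\frac1{n!}\int_{\R^n}e^{-h(K,u)}du=(n+1)\int_{\R^n}(1-h(K,u))_+\,du.
\end{equation}

\subsection{Cones}
A \emph{proper cone} is a closed convex cone that has interior points and contains no line. Its dual $C^*=\{u:\langle x,u\rangle\ge0\ \text{for all }x\in C\}$ is again proper. A cone is \emph{simplicial} if it is a linear image of the orthant, and $C$ is simplicial if and only if $C^*$ is. The function $\varphi_C$ is finite and continuous on $\inte C$, and homogeneous of degree $-N$. The measure $\varphi_C(x)\,dx$ is preserved by linear isomorphisms of cones. For the orthant, $\varphi_C(x)=1/(x_1\cdots x_N)$.

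We use the following form of Yudin's theorem; see \cite{AT}.

\begin{theorem}\label{yudin}
A proper cone $C\subset\R^N$ is simplicial if and only if $C\cap(C+u)$ is a translate of $C$ for every $u\in\R^N$.
\end{theorem}

\subsection{Monge--Amp\`ere mass}
For a smooth real function $H$ on an open subset of $\C^N$, let $\MA(H)=\det(\partial^2H/\partial z_j\partial\bar z_k)$. The next lemma is a standard consequence of the theory of Lelong numbers \cite[Chapter III]{Demailly}. A proof is given in the appendix.

\begin{lemma}\label{mass}
Let $f_1,\dots,f_m$ be holomorphic on an open set $G\subset\C^N$, and let $H=\sum_j|f_j|^2$. Assume that $H$ has exactly one zero $z_0$, that each $f_j$ vanishes at $z_0$ to order at least $p$, and that $\{H\le r\}$ is compact for every $r<1$. Then
$$
\int_{\{H<1\}}\MA(H)\ \ge\ \frac{(\pi p)^N}{N!}.
$$
\end{lemma}

\section{A planar domain with logarithmic harmonic measure}\label{domain}

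Fix $L>0$ and put $R=e^L$. We construct a domain for which the real part of harmonic measure has density $1/(Lt)$ on $(1,R)$.

\begin{lemma}\label{lens}
There is an injective holomorphic function $F$ on $\D$ with $F(\bar\zeta)=\overline{F(\zeta)}$ such that $\Omega=F(\D)$ and $W(\zeta)=\zeta F'(\zeta)$ have the following properties.
\begin{enumerate}
\item[\emph{(i)}] $\Omega\subset\{1<\re w<R\}$, and each non-empty vertical section of $\Omega$ is an interval symmetric about the real axis.
\item[\emph{(ii)}] $\im W>0$ and $\im F>0$ on the upper half of $\D$.
\item[\emph{(iii)}] If $0<|\theta|<\pi$, then
$$
\lim_{r\to1}\frac{\pi\,|\im W(re^{i\theta})|}{L\,\re F(re^{i\theta})}=1.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(\theta)=\exp(L(1-|\theta|/\pi))$ for $|\theta|\le\pi$. This is an even Lipschitz function on the circle, with values in $[1,R]$, and $Q'=-(L/\pi)\,Q\sgn\theta$ almost everywhere. Let $F$ be the holomorphic function whose real part is the Poisson integral of $Q$ and for which $F(0)$ is real. Then $F(\bar\zeta)=\overline{F(\zeta)}$ and $1<\re F<R$.

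In polar coordinates,
$$
\partial_\theta\re F=-\im W,\qquad r\,\partial_r\im F=\im W.
$$
By the first identity, $\im W$ is the Poisson integral of $(L/\pi)\,Q\sgn\theta$. This function is odd and is positive on $(0,\pi)$. Hence $\im W>0$ on the upper half of $\D$. The second identity then gives $\im F>0$ there, which proves (ii). Both boundary functions are continuous at every $\theta$ with $0<|\theta|<\pi$, and (iii) follows.

Let $0<r<1$. As $\theta$ runs from $0$ to $\pi$, the real part of $F(re^{i\theta})$ strictly decreases, and the imaginary part is positive except at the endpoints. So the image of the circle $|\zeta|=r$ is a Jordan curve, made of the graph of a function that is positive between its endpoints and the mirror image of that graph. By the argument principle, $F$ maps $r\D$ bijectively onto the region between the two graphs. Letting $r\to1$ gives injectivity and (i).
\end{proof}

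Let $g=F^{-1}:\Omega\longrightarrow\D$. For integers $p\ge1$ put
$$
k_p=|(g^p)'|^2=p^2|g|^{2p-2}|g'|^2.
$$

\begin{lemma}\label{kernel}
We have $\int_\Omega k_p=\pi p$. For each $\varepsilon\in(0,1)$ there is a continuous function $\chi:\Omega\longrightarrow[0,1]$, independent of $p$, with the following properties.
\begin{enumerate}
\item[\emph{(i)}] $\displaystyle\eta_p:=\frac1{\pi p}\int_\Omega(1-\chi)k_p\longrightarrow0$ as $p\to\infty$.
\item[\emph{(ii)}] If $t+iy\in\Omega$, then
$$
\Big|\int_0^y(\chi k_p)(t+iv)\,dv\Big|\le\frac{\pi p}{2(1-\varepsilon)L}\cdot\frac{|g(t+iy)|^{2p}}{t}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a continuous function $\chi_0:\R\longrightarrow[0,1]$ that vanishes on $(-\infty,1-\varepsilon]$ and equals $1$ on $[1-\varepsilon/2,\infty)$. Define
$$
\chi(F(\zeta))=\chi_0\Big(\frac{\pi|\im W(\zeta)|}{L\re F(\zeta)}\Big).
$$
For a bounded continuous function $f$ on $\Omega$, the substitution $w=F(\sigma^{1/(2p)}e^{i\theta})$ gives
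$$
\int_\Omega fk_p=\frac p2\int_0^1\int_{-\pi}^{\pi}f\big(F(\sigma^{1/(2p)}e^{i\theta})\big)\,d\theta\,d\sigma.
$$
With $f=1$ we get the total mass. With $f=1-\chi$ we get (i), by Lemma~\ref{lens}(iii) and dominated convergence.

The functions $\chi$, $k_p$ and $|g|$ are invariant under conjugation. So in (ii) we may assume $y>0$. Let $w=t+iv$ with $0<v\le y$. Then $w\in\Omega$, and $g(w)$ lies in the upper half of $\D$. Write $W=W(g(w))$, so that $g'(w)/g(w)=1/W$. Then
$$
k_p(w)=\frac{p^2|g(w)|^{2p}}{|W|^2},\qquad
\partial_v|g(w)|^{2p}=2p\,|g(w)|^{2p}\,\frac{\im W}{|W|^2}>0.
$$
Thus $k_p=\frac p2\,\partial_v|g|^{2p}/\im W$. Wherever $\chi\ne0$ we have $\im W\ge(1-\varepsilon)Lt/\pi$. Therefore
$$
\chi k_p\le\frac{\pi p}{2(1-\varepsilon)Lt}\,\partial_v|g|^{2p}
$$
along the whole segment. Integration over $v$ gives (ii).
\end{proof}

\section{The volume of order intervals}\label{intervals}

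Let $c\in\R^N$. Let $U\subset\R^N$ be a compact set that spans $\R^N$ and satisfies $\langle c,u\rangle=1$ for all $u\in U$. With $R=e^L$, define the convex body
$$
P_U=\{x\in\R^N:1\le\langle x,u\rangle\le R\ \text{ for all }u\in U\}.
$$
If $\langle x,\cdot\rangle$ is positive on $U$, put
$$
B_U(x)=\conv\Big\{\pm\frac{u}{\langle x,u\rangle}:u\in U\Big\}.
$$
The main step of the paper is the following estimate.

\begin{proposition}\label{key}
We have
$$
\int_{P_U}V_N(B_U(x))\,dx\ \ge\ \frac{(2L)^N}{N!}.
$$
\end{proposition}

\begin{proof}
Assume first that $U=\{u_1,\dots,u_m\}$ is finite. For $z=x+iy\in\C^N$ we abbreviate $\ell_j=\langle z,u_j\rangle$, $t_j=\langle x,u_j\rangle$ and $v_j=\langle y,u_j\rangle$. Fix $\varepsilon\in(0,1)$, let $\chi$ be as in Lemma~\ref{kernel}, and put
$$
G=\{z\in\C^N:\ell_j\in\Omega\text{ for all }j\},\qquad H(z)=\sum_{j=1}^m|g(\ell_j)|^{2p}.
$$

\medskip
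\noindent{\bf Claim 1.} {\em The matrix $M(z)=\sum_j(\chi k_p)(\ell_j)\,u_ju_j^T$ satisfies}
$$
\int_{\{H<1\}}\det M\ \ge\ (\pi p)^N\Big(\frac1{N!}-N\binom mN\eta_p\Big).
$$

The $u_j$ span $\R^N$ and $\langle c,u_j\rangle=1$. So the only zero of $H$ is $z_0=F(0)c$, and each $g(\ell_j)^p$ vanishes there to order $p$. If $r<1$, then on $\{H\le r\}$ every $\ell_j$ lies in a fixed compact subset of $\Omega$. Hence $\{H\le r\}$ is compact. By Lemma~\ref{mass},
$$
\int_{\{H<1\}}\MA(H)\ge\frac{(\pi p)^N}{N!}.
$$
The complex Hessian of $H$ is the real matrix $\sum_jk_p(\ell_j)u_ju_j^T$. For a set $I$ of $N$ indices, let $d_I=\det(u_j)_{j\in I}$. The Cauchy--Binet formula gives
\begin{align*}
\MA(H)-\det M&=\sum_Id_I^2\Big(1-\prod_{j\in I}\chi(\ell_j)\Big)\prod_{j\in I}k_p(\ell_j)\\
&\le\sum_I\sum_{l\in I}d_I^2\,(1-\chi(\ell_l))\prod_{j\in I}k_p(\ell_j).
\end{align*}
If $d_I\ne0$, then $z\mapsto(\ell_j)_{j\in I}$ has real Jacobian $d_I^2$ and maps $G$ injectively into $\Omega^N$. By Lemma~\ref{kernel}, each term of the last double sum has integral at most $\eta_p(\pi p)^N$ over $G$. This proves the claim.

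\medskip
\noindent{\bf Claim 2.} {\em For $x\in\R^N$ let $E_x=\{y:x+iy\in G,\ H(x+iy)<1\}$. If $x\notin P_U$, then $E_x$ is empty. If $x\in P_U$, then}
$$
\int_{E_x}\det M(x+iy)\,dy\ \le\ \kappa^N\,V_N(B_U(x)),\qquad\kappa=\frac{\pi p}{2(1-\varepsilon)L}.
$$

By Lemma~\ref{lens}(i), the set $Y_x=\{y:x+iy\in G\}$ is open and convex, and it is empty unless $x\in P_U$. On $Y_x$ define
$$
T(y)=\sum_{j=1}^m\Big(\int_0^{v_j}(\chi k_p)(t_j+iv)\,dv\Big)u_j.
$$
This map is of class $C^1$, and its derivative is the positive semidefinite matrix $M(x+iy)$.

Suppose that $T(y)=T(y')$ with $y\ne y'$. Then the non-negative continuous function $\langle M(y'-y),y'-y\rangle$ has integral zero over the segment from $y$ to $y'$. So $M(x+iy)$ is singular. Consequently $T$ is injective on the open set where $\det M>0$.

By Lemma~\ref{kernel}(ii),
$$
T(y)=\kappa\sum_j\lambda_j\frac{u_j}{t_j}\qquad\text{with}\qquad\sum_j|\lambda_j|\le H(x+iy).
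$$
Hence $T(E_x)\subset\kappa B_U(x)$. The claim follows from the change of variables formula.

\medskip
The two claims and Fubini's theorem yield
$$
\frac1{N!}-N\binom mN\eta_p\ \le\ \frac1{(2(1-\varepsilon)L)^N}\int_{P_U}V_N(B_U(x))\,dx.
$$
Let $p\to\infty$ and then $\varepsilon\to0$. This proves the proposition for finite $U$.

In general, choose finite spanning sets $U_1\subset U_2\subset\cdots$ whose union is dense in $U$. The compact sets $P_{U_l}$ decrease to $P_U$. For large $l$ they lie in $\{x:\langle x,u\rangle\ge1/2\text{ for all }u\in U\}$. On this set, $B_{U_l}(x)\subset B_U(x)$ and $V_N(B_U(x))$ is bounded. The result follows by dominated convergence.
\end{proof}

From now on $C$ is a proper cone, $c\in\inte C$, and $U=\{u\in C^*:\langle c,u\rangle=1\}$. Then $P_U=[c,Rc]$. For $x\in\inte C$ we write $B(x)=B_U(x)$.

The next lemma is the inequality of Rogers and Shephard \cite{RS58} for the convex hull of a body and its reflection in a parallel hyperplane. We give the short proof in the form we need.

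\begin{lemma}\label{RS cone}
If $x\in\inte C$, then $N!\,V_N(B(x))\le2^N\varphi_C(x)$. If equality holds for some $x$, then $C$ is simplicial.
\end{lemma}

\begin{proof}
The body $B(x)$ is the unit ball of the norm
$$
\|u\|_x=\min\{\langle x,q+q'\rangle:q,q'\in C^*,\ u=q'-q\}.
$$
Hence $N!\,V_N(B(x))=\int_{\R^N}e^{-\|u\|_x}du$. The substitution $q'=q+u$ gives
$$
\varphi_C(x)^2=\int_{\R^N}J(u)\,du,\qquad J(u)=\int_{C^*\cap(C^*-u)}e^{-\langle x,u+2q\rangle}dq.
$$
Let $(q_0,q_0+u)$ attain the minimum that defines $\|u\|_x$. Then $q_0+C^*\subset C^*\cap(C^*-u)$, so
$$
J(u)\ge e^{-\|u\|_x}\varphi_C(2x)=2^{-N}e^{-\|u\|_x}\varphi_C(x).
$$
Integration over $u$ proves the inequality.

The function $J$ is continuous by dominated convergence, since its integrand is at most $e^{-\langle x,q\rangle}$. So equality in the lemma forces equality in the last display for every $u$. Then the closed convex sets $q_0+C^*$ and $C^*\cap(C^*-u)$ coincide. By Theorem~\ref{yudin}, $C^*$ is simplicial, and hence so is $C$.
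\end{proof}

\begin{proof}[Proof of Theorem~\ref{cones}]
By Lemma~\ref{RS cone} and Proposition~\ref{key},
$$
\int_{[c,Rc]}\varphi_C\ \ge\ \frac{N!}{2^N}\int_{[c,Rc]}V_N(B(x))\,dx\ \ge\ L^N.
$$
If the two outer terms are equal, then equality holds in Lemma~\ref{RS cone} for almost every $x\in[c,Rc]$. So $C$ is simplicial. Conversely, if $C$ is simplicial, we may assume that it is the orthant and that $c=(1,\dots,1)$. The integral is then $(\int_1^Rdt/t)^N=L^N$.
\end{proof}

The limiting case is as follows.

\begin{corollary}\label{limit}
We have $V_N([0,c])\,\varphi_C(c)\ge1$, with equality if and only if $C$ is simplicial.
\end{corollary}

\begin{proof}
Note that $[c,Rc]=c+(R-1)[0,c]$, and that $B(x)\subset B(c)$ for $x\in[c,Rc]$. So Proposition~\ref{key} gives
$$
(R-1)^N\,V_N([0,c])\,V_N(B(c))\ge\frac{(2\log R)^N}{N!}.
$$
Letting $R\to1$, we obtain
\begin{equation}\label{mahler interval}
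V_N([0,c])\,V_N(B(c))\ge\frac{2^N}{N!}.
\end{equation}
Lemma~\ref{RS cone} at $x=c$ gives the inequality, and shows that equality forces $C$ to be simplicial. For the orthant, equality is clear.
\end{proof}

\begin{remark}\label{rem mahler}
The body $[0,c]-c/2$ is $o$-symmetric, and its polar is $2B(c)$. So \eqref{mahler interval} is the symmetric Mahler inequality for this body. Together with Lemma~\ref{RS cone}, this is the short route from \cite{OA1} and \cite{RS58} to Corollary~\ref{limit} and Theorem~\ref{makai}.

Since $\varphi_C$ is convex, Corollary~\ref{limit} and Jensen's inequality give
$$
\int_{[c,Rc]}\varphi_C\ \ge\ \Big(\frac{2(R-1)}{R+1}\Big)^N=\big(2\tanh(L/2)\big)^N.
$$
This is smaller than the bound of Theorem~\ref{cones} for every $L>0$, and it stays bounded as $L\to\infty$.
\end{remark}

We also record the projective form of Theorem~\ref{cones}. For $M\in\K^n_n$, let $d$ be the Hilbert metric of $\inte M$, normalized as the logarithm of the cross ratio. For a Borel set $E\subset\inte M$, let $\mu(E)=\int_EV_n((M-x)^\circ)\,dx$. Up to a constant, this is the Holmes--Thompson volume of the Funk metric.

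\begin{corollary}\label{hilbert}
For every $x_0\in\inte M$ and $L>0$,
$$
\int_0^L\mu(\{x:d(x_0,x)\le s\})\,ds\ \ge\ \frac{L^{n+1}}{n!},
$$
with equality if and only if $M$ is a simplex.
\end{corollary}

\begin{proof}
Take $C=\{\tau(x,1):\tau\ge0,\ x\in M\}$ and $c=(x_0,1)$. By \eqref{polar volume},
$$
\varphi_C(\tau(x,1))=n!\,\tau^{-n-1}V_n((M-x)^\circ),
$$
and the volume element is $\tau^nd\tau\,dx$. Let $m_-$ and $m_+$ be the minimum and the maximum of $\langle(x,1),\cdot\rangle$ on $U$. Then $d(x_0,x)=\log(m_+/m_-)$, and $\tau(x,1)\in[c,Rc]$ exactly when $1/m_-\le\tau\le R/m_+$. Hence
$$
\int_{[c,Rc]}\varphi_C=n!\int_{\inte M}\big(L-d(x_0,x)\big)_+\,d\mu(x),
$$
and Theorem~\ref{cones} applies.
\end{proof}

\section{The Minkowski additive case}\label{additive}

Let $K\in\K^n_n$ and $N=n+1$. In this section $C$ is the cone whose dual is
$$
C^*=\{\lambda(z,1):\lambda\ge0,\ z\in K\},
$$
and $c=(0,1)$. Then $U=K\times\{1\}$, and $C$ is simplicial if and only if $K$ is a simplex. For $(y,\tau)\in\inte C$,
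\begin{equation}\label{phi K}
\varphi_C(y,\tau)=\int_K\int_0^\infty e^{-\lambda(\tau+\langle y,z\rangle)}\lambda^n\,d\lambda\,dz=n!\int_K\frac{dz}{(\tau+\langle y,z\rangle)^{n+1}}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{cones}, it is enough to prove that
\begin{equation}\label{identity}
\int_{[c,Rc]}\varphi_C=n!\int_0^L\PV_s(K)\,ds.
\end{equation}
Insert \eqref{phi K} and integrate first over $(y,\tau)$, with $z\in K$ fixed. Substitute $\sigma=\tau+\langle y,z\rangle$ and $y=\sigma v$, so that $\sigma^{-n-1}dy\,d\tau=dv\,d\sigma/\sigma$. Put $h_\pm=h(K-z,\pm v)\ge0$.

The point $(y,\tau)$ lies in $[c,Rc]$ when $1\le\tau+\langle y,z'\rangle\le R$ for all $z'\in K$. In the new variables this reads
$$
\sigma>0,\qquad\sigma(1-h_-)\ge1,\qquad\sigma(1+h_+)\le R.
$$
The measure of this set of $\sigma$ with respect to $d\sigma/\sigma$ is $(L-\delta)_+$. Here $\delta=\log\frac{1+h_+}{1-h_-}\ge0$ if $h_-<1$, and $\delta=\infty$ otherwise.

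Now $(L-\delta)_+$ is the length of $\{s\in(0,L):\delta\le s\}$, and
$$
\delta\le s\iff h_++e^sh_-\le e^s-1\iff h(\Phi_sK-z,-v)\le1.
$$
So integration over $v$ gives $\int_0^LV_n((\Phi_sK-z)^\circ)\,ds$. Integration over $z$ then gives \eqref{identity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{makai}]
We have
$$
[0,c]=\{(y,\tau):h(K,-y)\le\tau\le1-h(K,y)\}.
$$
By \eqref{polar volume} and \eqref{phi K},
$$
V_N([0,c])=\int_{\R^n}(1-h(DK,y))_+\,dy=\frac{V_n((DK)^\circ)}{n+1},\qquad\varphi_C(c)=n!\,V_n(K).
$$
The theorem, with its equality case, is now Corollary~\ref{limit}.
\end{proof}

\begin{corollary}\label{operators}
Let $\Phi$ be as in Theorem~\ref{ACS}(i) or (ii), normalized by $V_n(\Phi B^n)=V_n(B^n)$. For all $K\in\K^n_n$ and $z\in\inte\Phi K$,
$$
V_n(K)\,V_n\big((\Phi K-z)^\circ\big)\ \ge\ 2^n\,\frac{n+1}{n!}.
$$
Equality holds if and only if $K$ is a simplex, $z=0$, and $\Phi=gD$ for some $g\in\GL(n)$.
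\end{corollary}

\begin{proof}
In both cases $D(\Phi K)=g_0(DK)$ for some $g_0\in\GL(n)$ with $|\det g_0|=1$. The function $t\mapsto t^{-n}$ is strictly convex. So \eqref{polar volume} gives
$$
V_n\big((\Phi K-z)^\circ\big)\ge V_n\big((\tfrac12D\Phi K)^\circ\big)=2^nV_n\big((DK)^\circ\big),
$$
with equality if and only if $\Phi K-z$ is $o$-symmetric. Now apply Theorem~\ref{makai}. In case (ii), $aK+b(-K)$ has a centre of symmetry only if $a=b$ or $K$ has one. A simplex of dimension at least two has none. This gives the equality case.
\end{proof}

\section{The lattice case}\label{sec lattice}

Let $\Pi:\R^{n+1}\longrightarrow\R^{n+1}/\R(1,\dots,1)$ be the quotient map. Let $f_0,\dots,f_n$ be the images of the standard basis vectors, and put
$$
Z=\Pi([0,1]^{n+1})=\Pi\big(\{x:\max_jx_j-\min_jx_j\le1\}\big).
$$
The equality case needs the following fact. It is proved in the appendix by the usual argument with belts; compare \cite{McMullen}.

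\begin{lemma}\label{tiling}
Let $n\ge2$. If the translates of $Z$ by a lattice $\Lambda$ form a tiling, then $f_1-f_0,\dots,f_n-f_0$ is a basis of $\Lambda$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{lattice}]
(i) Minkowski's second theorem \cite{Gruber} states that $\omega_1\cdots\omega_n\,V_n((DK)^\circ)\le2^n$. With Theorem~\ref{makai}, this gives the inequalities.

The simplex $T_n$ has volume $(n+1)/n!$. A non-zero $u\in\Z^n$ takes integer values on its vertices, and these values have sum zero and are not all zero. So $h(T_n,\pm u)\ge1$, with equality for $u=e_1$. Hence $\omega(T_n)=2$. The stated bodies therefore give equality.

Conversely, assume that the outer terms are equal, and scale so that $\omega(K)=2$. Minkowski's theorem gives $V_n((DK)^\circ)\le1$, and $V_n(K)=(n+1)/n!$. By Theorem~\ref{makai}, $K$ is a simplex $\conv\{a_0,\dots,a_n\}$ and $V_n((DK)^\circ)=1$. The translates of $(DK)^\circ$ by $\Z^n$ have disjoint interiors, so they tile $\R^n$.

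The linear isomorphism $u\mapsto\Pi(\langle u,a_0\rangle,\dots,\langle u,a_n\rangle)$ maps $(DK)^\circ$ onto $Z$. By Lemma~\ref{tiling}, there are a basis $u_1,\dots,u_n$ of $\Z^n$ and numbers $b_1,\dots,b_n$ such that
$$
\langle u_j,a_l\rangle=\delta_{jl}-\delta_{0l}+b_j,\qquad1\le j\le n,\quad0\le l\le n.
$$
The unimodular matrix with rows $u_1,\dots,u_n$ thus maps $K$ onto $T_n+b$.

\smallskip
(ii) The hypothesis says that $h(K^\circ,u)\ge1$ for all non-zero $u\in\Z^n$. Hence $\omega(K^\circ)\ge2$, and the inequality follows from (i). If equality holds, then $\omega(K^\circ)=2$ and $K^\circ=A(T_n+b)$ with $A\in\GL(n,\Z)$. Since $1\le h(T_n+b,\pm e_j)=1\pm b_j$ for every $j$, we get $b=0$. The converse is clear.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{mass}]
We may assume that $z_0=0$. Let $r\in(0,1)$ be a regular value of $H$. Then $E=\{H<r\}$ is bounded and has smooth boundary. By Stokes' theorem, $\int_E\MA(f)$ is a constant multiple of $\int_{\partial E}d^cf\wedge(dd^cf)^{N-1}$. So it depends only on the first derivatives of $f$ along $\partial E$.

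The function $\log H$ is smooth and plurisubharmonic away from $0$. Fix $0<q<p$. Choose $A$ such that $q\log(|z|^2+1)-A<\log r-2$ on $\overline E$. Since $H(z)=O(|z|^{2p})$, there is a ball $B\subset E$ centred at $0$ such that $\log H<q\log|z|^2-A-1$ on $B\setminus\{0\}$. For $0<\delta<1$ put
$$
\psi_\delta(z)=q\log(|z|^2+\delta)-A.
$$
Let $m:\R^2\longrightarrow\R$ be smooth, convex and non-decreasing in each variable, with $m(a,b)=\max(a,b)$ whenever $|a-b|\ge1$. Then $\psi=m(\log H,\psi_\delta)$ extends to a smooth plurisubharmonic function near $\overline E$. It equals $\psi_\delta$ on $B$ and $\log H$ near $\partial E$.

The functions $H$ and $r\psi$ have the same first derivatives along $\partial E$. Therefore
$$
\int_E\MA(H)=r^N\int_E\MA(\psi)\ge r^N\int_B\MA(\psi_\delta)=(rq)^N\int_B\frac{\delta}{(|z|^2+\delta)^{N+1}}.
$$
As $\delta\to0$, the last integral tends to $\pi^N/N!$. Now let $q\to p$, and let $r\to1$ through regular values.
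\end{proof}

\begin{proof}[Proof of Lemma~\ref{tiling}]
The body $Z$ is the zonotope $\sum_j[0,f_j]$, and any $n$ of the $f_j$ are linearly independent. Its facets are
$$
F_{jl}=f_j+\sum_{k\ne j,l}[0,f_k],\qquad j\ne l.
$$
The facet opposite to $F_{jl}$ is $F_{lj}=F_{jl}-(f_j-f_l)$.

The projection of $Z$ along any of its $(n-2)$-dimensional faces is a centrally symmetric hexagon. The vertex cones of such a hexagon cannot tile a half-plane. Indeed, at least two would be needed, and no two of them could be equal or opposite. Any other two have angles whose sum exceeds $\pi$.

Fix $j\ne l$. A generic point of $F_{jl}$ lies in the relative interior of $F'=F_{lj}+\lambda$ for some non-zero $\lambda\in\Lambda$. Suppose that $F'\ne F_{jl}$. The two facets are distinct translates of each other, and their relative interiors meet. So some $(n-2)$-dimensional face $E$ of $F_{jl}$ meets the relative interior of $F'$.

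Choose a generic point $x$ of $E$ in the relative interior of $F'$. In every tile that contains $x$, the point $x$ lies in the relative interior of a facet or an $(n-2)$-dimensional face parallel to $E$. Project the tangent cones of these tiles at $x$ along $E$. The tile $Z+\lambda$ gives a half-plane, and the other tiles fill the complementary half-plane. One of them, namely $Z$, gives a vertex cone of the hexagon. So none of them gives a half-plane, and all of them give vertex cones. This contradicts the previous paragraph.

Hence $F'=F_{jl}$, that is, $f_j-f_l=\lambda\in\Lambda$. The vectors $f_j-f_0$ generate a sublattice of index $n+1$ in $\Pi(\Z^{n+1})$. Its determinant is $(n+1)|\det(f_1,\dots,f_n)|$, which is the volume of $Z$ and hence the determinant of $\Lambda$. So this sublattice equals $\Lambda$.
\end{proof}

\end{document}
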